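\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theor]{Remarks}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\PP}{\mathbf P}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\lo}{\longrightarrow}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Period maps and monodromy kernels]{Topology of period maps and the monodromy kernel of even-dimensional hypersurfaces}
\author{Claude}
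\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the homomorphism of fundamental groups induced by the period map of smooth hypersurfaces. There are three results.

$1)$ In every even dimension $n\geq 2$ and every degree $d\geq 20$, the kernel of the monodromy representation is normally generated, up to finite index, by two explicit elements. One is the square of a meridian. The other is a commutator of two meridians, given by a word which depends neither on $n$ nor on $d$.

$2)$ The monodromy group of a Brieskorn--Pham singularity with large exponents and symmetric intersection form is presented, up to two central extensions, by Coxeter relations, triangle relations and one further relation.

$3)$ It follows from $1)$ and superrigidity that a local system on the space of smooth hypersurfaces which is trivial on these two loops comes, after a finite \'etale cover, from an algebraic representation through the period map.
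\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Period maps and arithmetic quotients}
A polarized variation of integral Hodge structures on a smooth quasi-projective variety $S$ has a period map $\Phi:S\lo \Ga\backslash D$, where $D=G/M$ is a period domain and $\Ga$ an arithmetic group. The target is rarely algebraic. Bakker, Klingler and Tsimerman \cite{BKT} showed that $\Phi$ is nevertheless definable in an o-minimal structure, and its image is now known to be quasi-projective \cite{BBT}.

These theorems do not say how much of the topology of $S$ is visible in $\Ga\backslash D$. As $D$ is simply connected, the first invariant to understand is the map induced by $\Phi$ on orbifold fundamental groups, that is, the monodromy representation $\pi_1(S)\lo\Ga$. For cubic surfaces, K3 surfaces or cubic fourfolds one studies it by identifying the moduli space with the complement of an arrangement in a locally symmetric variety. When Griffiths transversality is a non-trivial constraint, the period image has positive codimension and no such description is available.

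\subsection{The monodromy kernel of hypersurfaces}
Let $U_{n,d}$ be the complement of the discriminant in the projective space of hypersurfaces of degree $d$ in $\PP^{n+1}$. We assume throughout that $n\geq2$ is even. Let $V_\ZZ$ be the primitive middle cohomology of one such hypersurface, $V=V_\ZZ\otimes\QQ$, and
$$K_{n,d}:=\ker\bigl(\pi_1(U_{n,d})\lo O(V_\ZZ)\bigr).$$
This is the fundamental group of the smallest covering of $U_{n,d}$ on which the primitive cohomology becomes constant.

The study of $\pi_1(U_{n,d})$ was proposed by Dolgachev and Libgober \cite{DL}. The image of the monodromy is an explicit arithmetic group, by work of Beauville \cite{Be} and Ebeling \cite{Eb}. Carlson and Toledo \cite{CT} proved that for $d\geq3$ the kernel is large: it has a Zariski dense representation in a non-compact semisimple group. L\"onne \cite{Lo} found a presentation of $\pi_1(U_{n,d})$. To our knowledge, normal generators of $K_{n,d}$ have not been determined in large degree.

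By a \emph{meridian} we mean a loop going once around a smooth point of the discriminant. All meridians are conjugate. Each acts on $V_\ZZ$ as the reflection in a vanishing cycle, so its square lies in $K_{n,d}$. L\"onne's generators are meridians $\sigma_v$, indexed by $v\in\{1,\dots,d-1\}^{n+1}$. Write $(i,j)$ for the index $(i,j,d-1,\dots,d-1)$, and let $\sigma_1,\dots,\sigma_9$ be the generators with indices
\begin{equation}\label{nonagon}
v_1,\dots,v_9=(3,4),\,(2,3),\,(1,2),\,(1,1),\,(2,1),\,(3,1),\,(4,2),\,(4,3),\,(4,4).
\end{equation}
Set
$$\kappa:=\bigl[\,\sigma_9,\ (\sigma_1\cdots\sigma_7)\,\sigma_8\,(\sigma_1\cdots\sigma_7)^{-1}\bigr].$$
Our main result is:

\begin{theor}\label{main}
Let $n\geq 2$ be even and $d\geq20$, and let $\sigma$ be a meridian. The normal closure of $\sigma^2$ and $\kappa$ in $\pi_1(U_{n,d})$ is a subgroup of finite index of $K_{n,d}$.
\end{theor}

\begin{rems}
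\begin{itemize}
\item[(1)] The element $\kappa$ is the quotient of two meridians having the same vanishing cycle. Thus Theorem \ref{main} is a counterpart for hypersurfaces of Johnson's theorem \cite{Jo} that the Torelli group of a surface of genus at least three is normally generated by one bounding pair map.
\item[(2)] Arithmetic groups are finitely presented, so for each $(n,d)$ the group $K_{n,d}$ is normally generated by some finite set. The content of the theorem is that two explicit elements suffice, uniformly in $n$ and $d$.
\item[(3)] The theorem falls short of a complete description in two respects. We do not compute the finite quotient, and we do not decide whether $\kappa$ can be omitted. The bound $20$ has not been optimized. The method is topological, and gives nothing on the arithmetic questions about Hodge loci which remain open after \cite{BKT}.
\end{itemize}
\end{rems}

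Theorem \ref{main} gives a test, on two loops, for a local system to come from the period map.

\begin{cor}\label{rigid}
Let $n,d$ be as above, and let $\varrho:\pi_1(U_{n,d})\lo GL_N(\CC)$ be a representation with $\varrho(\sigma)^2=\varrho(\kappa)=1$. On a subgroup of finite index, the monodromy lifts to $\mathbf{Spin}(V)$ and $\varrho$ is the composite of this lift with an algebraic representation of $\mathbf{Spin}(V)_\CC$.
\end{cor}

\subsection{Presentations of arithmetic reflection groups}\label{presentations}
Theorem \ref{main} rests on a statement about reflection groups. Let $m\geq2$ and
$$I=[1,l_1]\times\dots\times[1,l_m]\subset\ZZ^m .$$
Two distinct points $v,w\in I$ are \emph{adjacent}, written $v\sim w$, if $v-w$ or $w-v$ lies in $\{0,1\}^m$. Let $\La$ be the free abelian group with basis $(\de_v)_{v\in I}$ and symmetric bilinear form
$$\de_v\cdot\de_v=2,\qquad \de_v\cdot\de_w=1\ \text{ if } v\sim w,\qquad \de_v\cdot\de_w=0\ \text{ otherwise}.$$
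Up to sign, this is the symmetric Milnor lattice of $x_1^{l_1+1}+\dots+x_m^{l_m+1}$, see \cite{Ph}. It may be degenerate. We write $(i,j)$ for $(i,j,l_3,\dots,l_m)$ and define $v_1,\dots,v_9$ by \eqref{nonagon}.

Let $W$ be the group generated by involutions $t_v$, $v\in I$, subject to the following relations:
\begin{itemize}
\item[(a)] $t_v$ and $t_w$ commute if $v\not\sim w$, and $t_vt_wt_v=t_wt_vt_w$ if $v\sim w$;
\item[(b)] $t_ut_vt_u$ commutes with $t_w$ if $u,v,w$ are pairwise adjacent;
\item[(c)] $t_{v_1}\cdots t_{v_7}t_{v_8}t_{v_7}\cdots t_{v_1}$ commutes with $t_{v_9}$.
\end{itemize}
For $\de\cdot\de=2$ put $s_\de(a)=a-(a\cdot\de)\de$. The reflections $s_{\de_v}$ satisfy these relations. For (c), note that $v_1,\dots,v_9$ form a cycle without chords, so that
\begin{equation}\label{beta}
\beta:=\de_{v_1}-\de_{v_2}+\dots-\de_{v_8}
\end{equation}
is orthogonal to $\de_{v_9}$. Hence $W$ acts on $\La$. Let $K_W$ be the kernel of this action.

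\begin{theor}\label{central}
Assume that $l_\nu\geq19$ for all $\nu$. There is a subgroup $Z\subset K_W$, central in $W$, such that $K_W/Z$ is central in $W/Z$. If $\La$ is non-degenerate then $K_W$ is finite.
\end{theor}

The proof constructs large abelian subgroups of $W$, which lift groups of Eichler transformations. An affine Weyl subgroup supplies a first one. A short computation (Lemma \ref{extension}) enlarges it one vertex at a time, under a connectivity condition on the graph. This condition fails at the first step, and relation (c) is used there and nowhere else. An element of $K_W$ which normalizes such an abelian subgroup compatibly with its action on $\La$ must centralize it. This gives centrality first for the part of $K_W$ supported in a large sub-box of $I$, and then for the part lying in a lift of the stabilizer of a hyperbolic plane. The simple connectivity of the complex of hyperbolic planes, proved by Galatius and Randal-Williams \cite{GRW}, shows that nothing else remains.

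Several ingredients have precedents. Translation lattices in the fundamental groups of discriminant complements occur in the work of Looijenga and van der Lek on simply elliptic and cusp singularities, see \cite{vdL}. Relations attached to cycles, like (b) and (c), were studied in \cite{CST} and \cite{BM}. The centrality argument is modelled on Steinberg's proof that $K_2$ is central \cite[\S5]{Mi}. Putman \cite{Pu} used simply connected complexes to find generators of Torelli groups.

\section{Preliminaries}

For $J\subset I$ we denote by $W_J\subset W$ the subgroup generated by the $t_v$, $v\in J$, and by $\La_J\subset\La$ the span of the $\de_v$, $v\in J$. Subsets of $I$ carry the induced graph structure. If $J$ is connected, the generators of $W_J$ are conjugate in $W_J$. The standard basis of $\ZZ^m$ is $\ep_1,\dots,\ep_m$, and a \emph{box} is a product of intervals.

\subsection{The discriminant complement}
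We multiply the intersection form on $V_\ZZ$ by $(-1)^{n/2}$, so that vanishing cycles have square $2$. We need the following part of L\"onne's theorem, together with Pham's computation of the intersection numbers.

\begin{theor}[\cite{Lo}, \cite{Ph}]\label{lonne}
Let $I=[1,d-1]^{n+1}$. The group $\pi_1(U_{n,d})$ is generated by meridians $\sigma_v$, $v\in I$. They commute if $v\not\sim w$, satisfy the braid relation if $v\sim w$, and satisfy $\sigma_u\sigma_v\sigma_w\sigma_u=\sigma_v\sigma_w\sigma_u\sigma_v$ for each suitably ordered triple of pairwise adjacent indices. Their vanishing cycles generate $V_\ZZ$ and, suitably oriented, have the same intersection numbers as the $\de_v$.
\end{theor}

For involutions the last relation says that $\sigma_u\sigma_v\sigma_u$ commutes with $\sigma_w$. The three elements then generate a quotient of the Weyl group of type $A_3$, in which (b) holds for every ordering. Hence $\pi_1(U_{n,d})/\langle\!\langle\sigma^2,\kappa\rangle\!\rangle$ is a quotient of $W$. Since $V_\ZZ$ is non-degenerate, it is the quotient of $\La$ by its radical. In particular $\kappa\in K_{n,d}$.

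\subsection{Vanishing lattices}
Let $L$ be an even lattice, possibly degenerate. Put
$$\Delta(L)=\{\de\in L\mid \de\cdot\de=2,\ \de\cdot L=\ZZ\}.$$
Let $O^\#(L)$ be the group of isometries which act trivially on the cokernel of $L\to\Hom(L,\ZZ)$ and preserve the orientation of maximal negative definite subspaces. A \emph{vanishing lattice} is a pair $(L,\Delta)$, where $\Delta$ is a set of vectors of square $2$ which generates $L$ and is a single orbit of the group $\Ga_\Delta$ generated by the $s_\de$, $\de\in\Delta$.

Let $E$ be the lattice of a box with $2\times6$ vertices, with its basis of vertices. It is the Milnor lattice of $x^3+y^7$, and is the orthogonal sum of $E_8$ and two hyperbolic planes. A vanishing lattice containing that of $x^3+y^7$ is complete in the sense of Ebeling, whose theorem then reads:

\begin{theor}[{\cite[\S5.3]{Eb}}]\label{ebeling}
Let $(L,\Delta)$ be a vanishing lattice such that $\Delta$ contains the basis of a copy of $E$. Then $\Delta=\Delta(L)$ and $\Ga_\Delta=O^\#(L)$.
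\end{theor}

A \emph{hyperbolic pair} is a pair $(e,f)$ of isotropic vectors with $e\cdot f=1$. For $a\in\{e,f\}^\perp$ the Eichler transformation
$$T(e,a):\ b\longmapsto b+(b\cdot a)e-(b\cdot e)a-\tfrac12(a\cdot a)(b\cdot e)e$$
is an isometry. It is additive in $a$, and
\begin{equation}\label{product}
T(e,\de)=s_{\de+e}\,s_\de\qquad\text{if }\de\cdot\de=2 .
\end{equation}

\begin{lem}\label{eichler}
Suppose that $L$ contains $E\oplus E$, and let $(e,f)$ be a hyperbolic pair in one of the two summands.
\begin{itemize}
\item[(1)] The $s_\de$, $\de\in\Delta(L)$, generate the same group as $s_{e+f}$ and the $T(e,a)$, $a\in L\cap\{e,f\}^\perp$. This remains true when these transformations act on a lattice containing $L$.
\item[(2)] This group is transitive on $\Delta(L)$ and on the hyperbolic pairs of $L$. It acts on $L$ as $O^\#(L)$, and $\Delta(L)$ generates $L$.
\end{itemize}
\end{lem}

\begin{proof}
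Any even lattice $L'$ containing $E$ is generated by $\Delta(L')$. Indeed $E$ is, and if $(e',f')$ is a hyperbolic pair in $E$ and $a\perp E$, then $a+e'+(1-\frac12a\cdot a)f'\in\Delta(L')$. Applying this to $\{e,f\}^\perp$ and using \eqref{product}, we see that every $T(e,a)$ is a product of reflections in elements of $\Delta(L)$. Conjugation by $s_{e+f}$ turns the $T(e,a)$ into the $T(f,a)$.

Let $b,b'\in L$ have the same square, with $b\cdot L=b'\cdot L=\ZZ$. Eichler's argument \cite[Prop.~3.3]{GHS} shows that they are equivalent under the $T(e,a)$ and $T(f,a)$. We recall it, as $L$ may be degenerate. The transformations with $a$ in a second hyperbolic plane act on the sum of the two planes as row and column operations on $2\times2$ matrices. So we may move $b$ and $b'$ into $\{e,f\}^\perp$. Choose $a,a'$ in this sublattice with $a\cdot b=a'\cdot b'=1$. Then $T(e,-a')\,T(f,b-b')\,T(e,a)$ sends $b$ to $b'$.

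Thus every element of $\Delta(L)$ is equivalent to $e+f$, which proves (1). Any hyperbolic pair is equivalent to some $(e,f')$, and a suitable $T(e,a)$ sends $f'$ to $f$. The rest follows from Theorem \ref{ebeling}.
\end{proof}

\subsection{The complex of hyperbolic pairs}
Let $\mathcal K(L)$ be the simplicial complex whose vertices are the hyperbolic pairs in $L$, and whose simplices are the sets of mutually orthogonal pairs. In the next statement $L$ may again be degenerate.

\begin{theor}[{\cite[Theorem 3.2]{GRW}}]\label{grw}
If $L$ contains an orthogonal sum of $g$ hyperbolic planes, then $\mathcal K(L)$ is $\lfloor (g-4)/2\rfloor$-connected.
\end{theor}

\section{Translation systems}

This section uses only the relations (a) and (b). It applies equally to any quotient of $W$ by a normal subgroup contained in $K_W$.

\subsection{Adding one vertex}

\begin{defi}
A translation system $(H,L,x)$ consists of a subgroup $H\subset W$, an $H$-stable subgroup $L\subset\La$, and a homomorphism $x:L\lo W$ such that $h\,x(a)\,h^{-1}=x(ha)$ for all $h\in H$ and $a\in L$.
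\end{defi}

\begin{lem}\label{extension}
Let $(H,L,x)$ be a translation system. Let $u\sim w$ be vertices with $t_u\in H$, $\de_u\in L$ and $\de_w\notin L\otimes\QQ$. Put $L'=L\cap\de_w^\perp$. Assume that:
\begin{itemize}
\item[(1)] $H$ is generated by $t_u$ and a subgroup $C$ which commutes with $t_w$ and fixes $\de_w$;
\item[(2)] $x(L')$ commutes with $t_w$;
\item[(3)] some $a\in L'$ satisfies $a\cdot\de_u=-1$.
\end{itemize}
Then $x$ extends to a translation system $(\langle H,t_w\rangle,\ L\oplus\ZZ\de_w,\ x)$.
\end{lem}

\begin{proof}
Put $b=t_ua=a+\de_u$. Then $b\cdot\de_w=1$, so $L=L'\oplus\ZZ b$ and $t_wb=b-\de_w$. Define
$$z:=t_w\,x(b)\,t_w=t_wt_u\,x(a)\,t_ut_w .$$
The braid relation and (2) give
$$t_uzt_u=(t_wt_ut_w)\,x(a)\,(t_wt_ut_w)=t_wt_u\,x(a)\,t_ut_w=z .$$
Both $z$ and $x(L')$ lie in the abelian group $t_wx(L)t_w$, so they commute. In particular $z$ commutes with $x(a)$ and with $t_u$, hence with $x(b)=t_ux(a)t_u$. Thus $z$ commutes with $x(L)$, and we can extend $x$ to a homomorphism by setting $x(b-\de_w)=z$.

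Equivariance under $t_w$ holds on $L'$ by (2), and on $b$ and $b-\de_w$ by definition. For the other generators it remains to be checked on $b-\de_w$. The element $t_u$ commutes with $z$, and it fixes $b-\de_w$ because $(b-\de_w)\cdot\de_u=-1+2-1=0$. For $c\in C$ we have
$$czc^{-1}=t_w\,x(cb)\,t_w=x(t_wcb)=x(ct_wb).\qedhere$$
\end{proof}

We now turn the hypotheses into a condition on the graph. Let $J\subset I$ and $w\in I\setminus J$. Let $N$ be the set of neighbours of $w$ in $J$, and $F=J\setminus N$. The set of \emph{good} edges of $N$ is the smallest set such that:
\begin{itemize}
\item an edge is good if some vertex of $F$ is adjacent to exactly one of its ends;
\item if a triangle in $N$ has a good edge, then all its edges are good.
\end{itemize}

\begin{defi}
The vertex $w$ can be attached to $J$ if $J$ and $F$ are non-empty and connected, and $N$ is non-empty and connected by good edges.
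\end{defi}

\begin{prop}\label{attach}
Consider a translation system $(\langle H_0,W_J\rangle,\ L_0\oplus\La_J,\ x)$ and a vertex $w$ which can be attached to $J$. Assume that $\de_w\notin(L_0\oplus\La_J)\otimes\QQ$, that $\de_w$ is orthogonal to $L_0$ and fixed by $H_0$, and that $t_w$ commutes with $H_0$, with $x(L_0)$ and with $x(\de_p)$ for one $p\in F$. Then the system extends to $J\cup\{w\}$, with the same $H_0$ and $L_0$.
\end{prop}

\begin{proof}
Let $\mathcal D$ consist of the $\de_q$, $q\in F$, and of the $\de_u-\de_{u'}$ for the edges $uu'$ of $N$. The reflections in these vectors lift to the elements $t_q$ and $t_ut_{u'}t_u$, which commute with $t_w$ by (a) and (b). Let $C$ be generated by these elements and $H_0$. Since $N$ is connected, condition (1) of Lemma \ref{extension} holds for any $u\in N$, and $L'$ is generated by $L_0$ and $\mathcal D$.

Let $M$ be the group of all $a$ such that $x(a)$ commutes with $t_w$. It is $C$-stable. Hence if $a\in M$, $\de\in\mathcal D$ and $a\cdot\de=\pm1$, then $\de\in M$. Starting from $\de_p$, this gives $\de_q\in M$ for all $q\in F$. It then gives $\de_u-\de_{u'}\in M$ for every good edge $uu'$, since $(\de_u-\de_{u'})\cdot(\de_u-\de_{u''})=1$ in a triangle. This proves condition (2).

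For condition (3), take $a=\de_{u'}-\de_u$ if $u$ has a neighbour $u'$ in $N$. Otherwise $u$ has a neighbour $q\in F$, and we take $a=-\de_q$.
\end{proof}

\subsection{Adding one layer}

\begin{lem}\label{layer}
Let $J$ be connected, and let $P\subset J$ be a box on which the $\tau$-th coordinate is constant. Suppose that $P+\ep_\tau\subset I\setminus J$ and that no vertex of $J\setminus P$ is adjacent to $P+\ep_\tau$. Assume one of the following:
\begin{itemize}
\item[(i)] $P-\ep_\tau\subset J$, and $J\setminus P$ is connected;
\item[(ii)] $P$ has dimension at least two, each of its non-trivial sides has at least three vertices, and $J\setminus P'$ is connected for every box $P'\subset P$ whose sides have at most two vertices.
\end{itemize}
Then the vertices of $P+\ep_\tau$ can be attached successively, in lexicographic order.
\end{lem}

\begin{proof}
Let $w=w'+\ep_\tau$ be the vertex to be attached. Put $P'=\{v\in P\mid w'-v\in\{0,1\}^m\}$. Then
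$$N=P'\cup\bigl((P'\setminus\{w'\})+\ep_\tau\bigr).$$
In both cases $J\setminus P'$ is connected, and every other vertex of $F$ is adjacent to $P\setminus P'$. Thus $F$ is connected.

In case (i), an edge $\{u,u+\ep_\nu\}$ of $P'$ is good because of the vertex $u+\ep_\nu-\ep_\tau$. An edge $\{u,u+\ep_\tau\}$ of $N$ is good because of $u-\ep_\tau$. These edges connect $N$.

In case (ii), an edge $\{u,u+\ep_\nu\}$ of $P'$ is good because one of $u-\ep_\nu$, $u+2\ep_\nu$ lies in $P\setminus P'$. Let $u_0$ be the smallest vertex of $P'$. By the triangle rule, all edges $u_0u$ of $P'$ are good. For $u\in P'\setminus\{u_0,w'\}$, the triangle $u_0,u,u+\ep_\tau$ then shows that $\{u_0,u+\ep_\tau\}$ is good.

It remains to reach $u_0+\ep_\tau$ when $u_0\neq w'$. If there is a vertex $u$ as above, use the triangle $u_0,u_0+\ep_\tau,u+\ep_\tau$. Otherwise $P'=\{u_0,u_0+\ep_\nu\}$ for some $\nu$. Let $\alpha\neq\nu$ be another direction of $P$. The $\alpha$-th coordinate of $w'$ is minimal in $P$, so $u_0+\ep_\alpha\in P\setminus P'$. This vertex is adjacent to $u_0$ and not to $u_0+\ep_\tau$.
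\end{proof}

The map $v\mapsto-v$ preserves adjacency. Hence the lemma also holds with $-\ep_\tau$ in place of $\ep_\tau$, the order being reversed.

\section{Proof of Theorem \ref{central}}

For $k\geq1$ put
$$B_k=\{v\in I\mid \text{the first two coordinates of $v$ are at least } k\}.$$
No vertex outside $B_k$ is adjacent to $B_{k+1}$. In this section we prove the first assertion of Theorem \ref{central}. The second is proved in Section \ref{finite}.

\subsection{Centrality on a large box}

\begin{prop}\label{box}
The group $Z:=K_W\cap W_{B_8}$ is central in $W$.
\end{prop}

\begin{proof}
Let $c=(3,3)$ and $y=(5,2)$. In the following picture $(1,1)$ is at the bottom left, and the edges are horizontal, vertical, or parallel to the rising diagonal.
$$\begin{matrix}
\cdot&\cdot&v_1&v_9&\cdot\\
\cdot&v_2&c&v_8&\cdot\\
v_3&\cdot&\cdot&v_7&y\\
v_4&v_5&v_6&\cdot&\cdot
\end{matrix}$$
Write $t_k=t_{v_k}$ and $\de_k=\de_{v_k}$. The set $O=\{c,v_2,\dots,v_8\}$ is a cycle of length eight without chords. Put
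$$\gamma=\de_1-\de_c,\qquad e=\gamma-\beta=-\de_c+\de_2-\de_3+\dots+\de_8,$$
with $\beta$ as in \eqref{beta}.

\smallskip
\emph{Step 1: an affine Weyl group.} Let $J_0=O\cup\{v_1\}$ and $t_\gamma=t_1t_ct_1$. Up to signs, $\de_1,\dots,\de_8,\gamma$ are simple roots of type $\tilde A_8$, with null vector $e$. The elements $t_1,\dots,t_8,t_\gamma$ generate $W_{J_0}$ and satisfy the corresponding Coxeter relations; the commutation of $t_\gamma$ with $t_2$ is an instance of (b). The geometric representation of a Coxeter group is faithful. Thus $W_{J_0}$ is the affine Weyl group of type $\tilde A_8$, acting faithfully on $\La_{J_0}$.

For $a\in\La_{J_0}$, let $x(a)\in W_{J_0}$ be the translation which acts on $\La_{J_0}$ by $b\mapsto b+(b\cdot a)e$. Then $(W_{J_0},\La_{J_0},x)$ is a translation system. As $O$ is of type $\tilde A_7$ with the same null vector, we have $x(\La_O)\subset W_O$.

\smallskip
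\emph{Step 2: the vertex $v_9$.} Its neighbours in $J_0$ form the path $v_1,c,v_8$. Conditions (1) and (3) of Lemma \ref{extension} hold as in the proof of Proposition \ref{attach}. The lattice $L'$ is generated by
$$\de_2,\ \dots,\ \de_7,\quad \de_c-\de_8,\quad \gamma .$$
The first seven vectors are, up to signs, simple roots of type $\tilde A_6$ with null vector $e$. Their images under $x$ therefore lie in the group generated by $t_2,\dots,t_7,t_ct_8t_c$, which commutes with $t_9$. Since $\gamma=\beta+e$, we also have
$$x(\gamma)=t_\gamma\cdot t_1\cdots t_7t_8t_7\cdots t_1 .$$
This commutes with $t_9$ by (b) and (c). So condition (2) holds, and the system extends to $J_0\cup\{v_9\}$.

\smallskip
\emph{Step 3: growing a box.} None of the vertices added from now on is adjacent to $O$. Their generators thus commute with $x(\de_4)\in W_O$. By Proposition \ref{attach}, with $H_0=1$ and $L_0=0$, we only have to check that they can be attached.

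We first add four vertices in the order below. Each time $F$ is connected, $N$ is one edge, and the vertex $q\in F$ is adjacent to exactly one of its ends.
$$\begin{array}{c|cccc}
w&(4,5)&(5,5)&(5,6)&(4,6)\\ \hline
N&v_1,\,v_9&v_9,\,(4,5)&(4,5),\,(5,5)&(4,5),\,(5,6)\\
q&v_2&v_8&v_1&v_9
\end{array}$$
These vertices form the square $[4,5]\times[5,6]$. By Lemma \ref{layer}(i) we enlarge it, first by rows and then by columns, to the rectangle $Q=[4,l_1]\times[5,l_2]$.

Let $Q'=[7,l_1]\times[7,l_2]\subset Q$. We thicken $Q'$ to $B_7$ by adding layers in the directions $-\ep_3,\dots,-\ep_m$ in turn. The vertices already present and lying outside $B_7$ form a connected set $T$. None of them is adjacent to a new layer, because the difference of the two indices has coordinates of both signs.

For the first layer in each direction we use Lemma \ref{layer}(ii), with $P$ the part of $B_7$ built so far. Here $P\setminus P'$ is connected. Indeed, it is the union of the coordinate slices of $P$ which miss $P'$; there are such slices in each direction of $P$, and slices in different directions meet. Moreover $T$ is adjacent to all vertices of one side of $Q'$, hence to $P\setminus P'$. For the later layers we use Lemma \ref{layer}(i).

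We obtain a translation system $(W_J,\La_J,x)$, where $J=J_0\cup\{v_9\}\cup Q\cup B_7$.

\smallskip
\emph{Step 4: recovering reflections from translations.} The set $J'=J\setminus\{v_7\}$ is connected, and $v_7$ is the only neighbour of $y$ in $J$. So $r=t_y$ commutes with $W_{J'}$.

The root $\de_7+e$ is the alternating sum along the path $O\setminus\{v_7\}$. The corresponding reflection $t\in W_O$ therefore lies in $W_{J'}$, where it is conjugate to a generator. Put $\xi=x(\de_7)=t\,t_7$. Using $t_7rt_7=rt_7r$ we find $\xi r\xi^{-1}=r\,t\,t_7\,t\,r=r\,\xi t\,r$, that is,
\begin{equation}\label{recover}
t=\xi^{-1}\,r\,\xi\,r\,\xi^{-1}\,r .
\end{equation}
The group generated by $r$ and $x(\La_J)$ is normalized by $W_{J'}$ and contains $t$. It thus contains $W_{J'}$.

An element of $K_W\cap W_{J'}$ commutes with $r$, and with $x(\La_J)$ by equivariance. It is therefore central in $W_{J'}$. Finally $W_{B_8}\subset W_{J'}$, and the generators of $W$ indexed by $I\setminus J'$ commute with $W_{B_8}$.
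\end{proof}

\subsection{Centrality on the stabilizer of a hyperbolic pair}
We now work in $\overline W=W/Z$, and keep the notations $t_v$ and $W_J$ for the images. The group $W_{B_8}$ now acts faithfully on $\La$. By Theorem \ref{ebeling}, the image of $\overline W$ in $O(\La)$ is $\Ga:=O^\#(\La)$.

The three boxes $[i,i+1]\times[11,16]$, for $i=11,14,17$, span an orthogonal sum $E^3\subset\La_{B_{11}}$. Choose mutually orthogonal hyperbolic pairs $h_i=(e_i,f_i)$, $1\leq i\leq4$, with $h_1,h_2$ in the first summand and $h_3,h_4$ in the second.

For $8\leq k\leq11$, Theorem \ref{ebeling} and Lemma \ref{eichler}(1) identify $W_{B_k}$ with the subgroup of $O(\La)$ generated by the $s_\de$, $\de\in\Delta(\La_{B_k})$. It is also generated by $s_{e_1+f_1}$ and the $T(e_1,a)$, $a\in\La_{B_k}\cap h_1^\perp$. We regard these transformations as elements of $\overline W$.

For $S=\{1\}$ or $\{1,2\}$, let $\La^S$ be the orthogonal complement of the $h_i$, $i\in S$, and let $\Ga_S=O^\#(\La^S)$ be their stabilizer in $\Ga$. Let $H_S\subset\overline W$ be generated by
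$$s_\de\ \text{ for }\ \de\in\Delta(\La_{B_{10}}\cap\La^S),\qquad\text{and}\qquad t_v\ \text{ for }\ v\notin B_{10}.$$

\begin{lem}\label{onto}
The image of $H_S$ in $\Ga$ is $\Ga_S$.
\end{lem}

\begin{proof}
The roots occurring in the definition of $H_S$ generate $\La^S$, and they include the basis of the third copy of $E$. Those of the first kind form one orbit by Lemma \ref{eichler}. Those of the second kind lie in one orbit because $I\setminus B_{10}$ is connected. The adjacent vertices $(10,19)$ and $(9,19)$ give a root of each kind, so the two orbits agree. Theorem \ref{ebeling} applies.
\end{proof}

\begin{prop}\label{levi}
The kernel $Z'$ of $H_{\{1\}}\lo\Ga_{\{1\}}$ is central in $\overline W$.
\end{prop}

\begin{proof}
Put $L_0=\La_{B_{10}}\cap h_1^\perp$ and $J=B_8\setminus B_{10}$. Let $H_0$ be generated by the $s_\de$, $\de\in\Delta(L_0)$. Then $L_0\oplus\La_J=\La_{B_8}\cap h_1^\perp$. As $W_{B_8}$ acts faithfully,
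$$x(a):=T(e_1,a)\in W_{B_8}$$
defines a translation system $(\langle H_0,W_J\rangle,\ L_0\oplus\La_J,\ x)$.

We enlarge $J$ to $I\setminus B_{10}$ by seven layers in the direction $-\ep_1$, followed by seven layers in the direction $-\ep_2$. Lemma \ref{layer}(i) applies to each of them. The new vertices are not adjacent to $B_9$, while $H_0$, $x(L_0)$ and the $x(\de_p)$ for $p\in B_9\setminus B_{10}$ all lie in $W_{B_9}$. Proposition \ref{attach} therefore yields a translation system $(H_{\{1\}},\La^{\{1\}},x)$.

Let $r=s_{e_1+f_1}\in W_{B_{11}}$. It commutes with $H_0$ by faithfulness, and with the $t_v$, $v\notin B_{10}$, by (a). The group $R$ generated by $r$ and $x(\La^{\{1\}})$ is thus normalized by $H_{\{1\}}$ and centralized by $Z'$. It contains $W_{B_8}$. Every $t_v$ with $v\notin B_{10}$ is conjugate under $H_{\{1\}}$ to a generator of $W_{B_8}$. Hence $R=\overline W$.
\end{proof}

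\subsection{End of the proof}
It remains to show that $\widehat W:=\overline W/Z'\lo\Ga$ is injective. We construct a surjective section. In $\widehat W$ the groups $H_{\{1\}}$ and $H_{\{1,2\}}\subset H_{\{1\}}$ map isomorphically onto $\Ga_{\{1\}}$ and $\Ga_{\{1,2\}}$.

For $i=1,2$, let $\theta_i$ be the isometry of $\La$ which exchanges $h_i$ with $h_{i+1}$, exchanges $e_4$ with $f_4$, and fixes the orthogonal complement of these three pairs. Each of the two exchanges reverses the orientation of maximal negative subspaces, so $\theta_i\in O^\#(E^3)$. By Lemma \ref{eichler} we may view $\theta_1$ and $\theta_2$ in $W_{B_{11}}$, where they generate a symmetric group $\mathfrak S_3$. The same lemma, applied to $E^3\cap h_1^\perp$, gives $\theta_2\in H_{\{1\}}$. The element $\theta_1$ permutes the generators of $H_{\{1,2\}}$, so it normalizes this group.

The complex $\mathcal K(\La)$ is simply connected by Theorem \ref{grw}, since $E^3$ contains six orthogonal hyperbolic planes. By Lemma \ref{eichler}(2), applied to $\La$, $\La^{\{1\}}$ and $\La^{\{1,2\}}$, the group $\Ga$ is transitive on ordered simplices of dimension $0$, $1$ and $2$. It therefore acts on the barycentric subdivision of the $2$-skeleton with one triangle as a strict fundamental domain. By \cite[Cor.~II.12.21]{BH}, $\Ga$ is the amalgam, along their intersections, of the stabilizers of the simplices $\{h_1\}$, $\{h_1,h_2\}$ and $\{h_1,h_2,h_3\}$. These are
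$$\Ga_{\{1\}},\qquad \Ga_{\{1,2\}}\rtimes\langle\theta_1\rangle,\qquad \Ga_{\{1,2,3\}}\rtimes\langle\theta_1,\theta_2\rangle,$$
where $\Ga_{\{1,2,3\}}$ fixes each of the three pairs.

The first two groups lift to $H_{\{1\}}$ and $H_{\{1,2\}}\rtimes\langle\theta_1\rangle$. The preimage of $\Ga_{\{1,2,3\}}$ in $H_{\{1\}}$ lies in $H_{\{1,2\}}$. It is normalized by $\theta_2\in H_{\{1\}}$, and by $\theta_1$, which normalizes $H_{\{1,2\}}$. So the third group lifts as well. The three lifts agree on the intersections, and they define a section $\Ga\lo\widehat W$.

The image of this section contains $H_{\{1\}}$ and its conjugates under $\mathfrak S_3$. Hence it contains the $t_v$, $v\notin B_{10}$, and the reflections in all elements of $\Delta(\La_{B_{10}})$ orthogonal to $h_2$ or to $h_3$. By \eqref{product} it contains $s_{e_1+f_1}$ and the $T(e_1,a)$, for $a\in L_0$ orthogonal to $h_2$ or to $h_3$. Such vectors generate $L_0$, so the image contains $W_{B_{10}}$. The section is therefore onto, and $K_W/Z=Z'$. With Propositions \ref{box} and \ref{levi}, this proves the first assertion of Theorem \ref{central}. \qed

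\section{The monodromy kernel: proof of Theorem \ref{main}}

\subsection{Central extensions}\label{finite}
Let $\mathcal R$ be the radical of $\La$, and let $\overline\Ga$ be the image of $W$ in $O(\La/\mathcal R)$. It is an arithmetic group by Theorem \ref{ebeling}. The box $I$ contains twelve pairwise non-adjacent boxes with $2\times6$ vertices, so the $\QQ$-rank of the orthogonal group is at least $24$. In this range Borel's theorem \cite{Bo} represents every class in $H^2(\overline\Ga,\RR)$ by an invariant $2$-form on the symmetric space of $SO(p,q)$. There is no non-zero such form when $p,q\geq3$. Thus $H_2(\overline\Ga,\QQ)=0$.

\begin{lem}\label{borel}
Let $1\to A\to G_1\to G_2\to1$ be a central extension. Assume that $G_1$ is generated by finitely many involutions, and that $G_2$ maps onto $\overline\Ga$ with finite kernel. Then $A$ is finite.
\end{lem}

\begin{proof}
The group $G_2$ is finitely presented and has the rational homology of $\overline\Ga$. So $H_2(G_2,\ZZ)$ is finite. The group $H_1(G_1,\ZZ)$ is finite too, and the sequence $H_2(G_2,\ZZ)\to A\to H_1(G_1,\ZZ)$ is exact.
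\end{proof}

If $\mathcal R=0$, two applications of this lemma show that $K_W/Z$, and then $Z$, are finite. This completes the proof of Theorem \ref{central}.

\subsection{The radical}
From now on $I=[1,d-1]^{n+1}$ with $d\geq20$, so that $\La/\mathcal R=V_\ZZ$. Put
$$\Pi=\pi_1(U_{n,d})/\langle\!\langle\sigma^2,\kappa\rangle\!\rangle .$$
It is a quotient of $W$, and we must show that the kernel $K_\Pi$ of $\Pi\lo\overline\Ga$ is finite. The radical $\mathcal R$ is not zero. Its contribution is controlled by the following vanishing.

\begin{lem}\label{H1}
$H^1(\Pi,V)=0$.
\end{lem}

\begin{proof}
Let $\PP$ be the projective space of all hypersurfaces, and $\VV$ the local system on $U_{n,d}$ with fibre $V$. Meridians have finite order in $\Pi$. Hence $H^1(\Pi,V)$ injects into the group of classes in $H^1(U_{n,d},\VV)$ whose restriction to a meridian is zero.

This group is $H^1(\PP^\circ,j_*\VV)$, where $\PP^\circ$ is the complement of the singular locus of the discriminant and $j:U_{n,d}\to\PP^\circ$ is the inclusion. It equals $IH^1(\PP,\VV)$, since the truncations defining the intersection complex along strata of codimension at least two do not affect degrees $0$ and $1$.

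By the decomposition theorem \cite{BBD}, $IH^1(\PP,\VV)$ is a direct summand of $H^{n+1}(\mathcal X,\QQ)$, where $\mathcal X\to\PP$ is the universal hypersurface. But $\mathcal X$ is a projective bundle over $\PP^{n+1}$, and $n+1$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\widetilde K$ be the kernel of $W\lo\overline\Ga$. The group $W$ fixes $\mathcal R$ pointwise. Through a splitting $\La_\QQ=\mathcal R_\QQ\oplus V$, its action on $\La_\QQ$ is thus described by a cocycle
$$\phi:W\lo\Hom(V,\mathcal R_\QQ)\simeq V\otimes\mathcal R_\QQ .$$
The restriction of $\phi$ embeds $\widetilde K/K_W$ equivariantly in $\Hom(V_\ZZ,\mathcal R)$.

Let $Y\subset K_\Pi$ be the image of $K_W$. Then $K_\Pi/Y$ is a quotient of $\widetilde K/K_W$, hence a finitely generated abelian group. Suppose that it is infinite. As $V$ is an absolutely irreducible $\overline\Ga$-module, there is then a non-zero equivariant homomorphism $K_\Pi/Y\to V$. Its pull-back to $\widetilde K$ is the restriction of $(1\otimes\ell)\circ\phi$, for some linear form $\ell$ on $\mathcal R_\QQ$. This cocycle vanishes on the kernel of $W\to\Pi$, so it descends to $\Pi$. It is not a coboundary, because it is non-zero on $K_\Pi$, which acts trivially on $V$. This contradicts Lemma \ref{H1}.

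So $\Pi/Y$ maps onto $\overline\Ga$ with finite kernel. By Theorem \ref{central}, $\Pi$ is obtained from $\Pi/Y$ by two successive central extensions. Both have finite kernel by Lemma \ref{borel}. Hence $K_\Pi$ is finite.
\end{proof}

\subsection{Theorem \ref{main} implies Corollary \ref{rigid}}
By Theorem \ref{main}, the group $\varrho(K_{n,d})$ is finite. By Selberg's lemma, $\pi_1(U_{n,d})$ has a subgroup $\pi'$ of finite index with $\varrho(\pi')$ torsion-free. On $\pi'$, the representation $\varrho$ then factors through a subgroup of finite index of $\overline\Ga$. After shrinking $\pi'$, this subgroup lifts to an arithmetic subgroup of $\mathbf{Spin}(V)$, a simply connected group of $\QQ$-rank at least two. By Margulis superrigidity \cite[Ch.~VIII]{Ma}, every finite-dimensional complex representation of such an arithmetic subgroup agrees with an algebraic representation on a subgroup of finite index. \qed

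\end{document}
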